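\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\ucr}[1]{\mathrm{cr}(#1)}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\tp}{top}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{Crossing numbers of complete multipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Harborth's conjecture from 1971 gives an explicit formula $Z(n_1,\dots,n_t)$ for the crossing number of the complete multipartite graph $K_{n_1,\dots,n_t}$. The case of two parts is Zarankiewicz's conjecture, and the case where all parts have size one is Hill's conjecture. These two cases were recently settled by OpenAI. Using polynomials on line arrangements in characteristic two, we prove Harborth's conjecture for any number of parts of any sizes. In particular, $\ucr{K_{n,n,n}}=9n^4/16+O(n^3)$.

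We also obtain information about the optimal drawings. For example, in every optimal drawing of $K_{2a,2b}$ with $a,b\ge2$, a walk that goes straight ahead at every vertex closes up after four steps.
\end{abstract}

\section{Introduction}

The \emph{crossing number} $\ucr G$ of a graph $G$ is the least number of edge crossings with which $G$ can be drawn in the plane. Write
\[
X(a):=\Big\lfloor\frac a2\Big\rfloor\Big\lfloor\frac{a-1}2\Big\rfloor .
\]
In response to Tur\'an's brick factory problem, Zarankiewicz~\cite{Zar} drew $K_{m,n}$ with $Z(m,n):=X(m)X(n)$ crossings. A few years later Hill drew $K_n$ with $H(n):=\frac14X(n)X(n-2)$ crossings~\cite{HH}. Both constructions were conjectured to be optimal. Kleitman~\cite{Kle} confirmed the first conjecture for $\min\{m,n\}\le6$. A long series of asymptotic estimates led to the flag algebra bounds of Balogh, Layman, Lidick\'y, Pfender, Salazar, Spiro and Volec~\cite{BLL},
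\[
\ucr{K_{n,n}}\ge(0.96936+o(1))Z(n,n),\qquad \ucr{K_n}\ge(0.9899+o(1))H(n).
\]
Proofs of both conjectures were made public in October 2026.

\begin{theorem}[OpenAI~\cite{OAIb,OAIc}]\label{thm:oai}
$\ucr{K_{m,n}}=Z(m,n)$ and $\ucr{K_n}=H(n)$.
\end{theorem}

Balko~\cite{Bal} and Salazar~\cite{Sal} gave expositions and extensions of the proof for $K_n$. Schaefer and \v Stefankovi\v c~\cite{SS} showed that both formulas also hold for the independent odd crossing number.

The two graphs in Theorem~\ref{thm:oai} are the extreme members of the family of complete multipartite graphs, and there is a conjecture for the whole family. Let $t\ge2$ and $n=n_1+\dots+n_t$. Let $\varepsilon_i\in\{0,1\}$ be the parity of $n_i$, and let $c=\sum_i\varepsilon_i$ be the number of odd parts. Define
\begin{align*}
Z(n_1,\dots,n_t):={}&\sum_iX(n_i)X(n-n_i)-\sum_{i<j}X(n_i)X(n_j)\\
&+\frac18\bigg(3\sum_{i<j<k<l}n_in_jn_kn_l+3\binom{\lfloor c/2\rfloor}2-\sum_{i<j}n_in_j\Big\lfloor\frac{c-\varepsilon_i-\varepsilon_j}2\Big\rfloor\bigg).
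\end{align*}
This is Zarankiewicz's number when $t=2$, and it is $H(n)$ when every $n_i$ is $1$.

\begin{theorem}[Harborth~\cite{Har}; see also~\cite{CHN}]\label{thm:upper}
$\ucr{K_{n_1,\dots,n_t}}\le Z(n_1,\dots,n_t)$.
\end{theorem}

\begin{conjecture}[Harborth's conjecture]\label{conj}
Equality always holds in Theorem~\ref{thm:upper}.
\end{conjecture}

Outside Theorem~\ref{thm:oai}, the known cases are rather special. Asano~\cite{Asa} settled $K_{1,3,n}$ and $K_{2,3,n}$, and further families with small parts were treated by Ho~\cite{Ho} and others. The survey~\cite{CHN} lists $K_{3,3,n}$ as open. Balko~\cite{Bal} deduced from Theorem~\ref{thm:oai} the crossing number of $K_n$ with one edge or a perfect matching removed. For three large parts, the best bound we know of is the following.

\begin{theorem}[Gethner, Hogben, Lidick\'y, Pfender, Ruiz and Young~\cite{Get}]
For large $n$, $\ucr{K_{n,n,n}}\ge0.666\,Z(n,n,n)$.
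\end{theorem}

The same authors obtained the factor $0.973$ for rectilinear drawings. Our main result is Conjecture~\ref{conj} in full.

\begin{theorem}\label{thm:main}
For all $t\ge2$ and all positive integers $n_1,\dots,n_t$,
\[
\ucr{K_{n_1,\dots,n_t}}=Z(n_1,\dots,n_t).
\]
\end{theorem}

Theorem~\ref{thm:main} contains Theorem~\ref{thm:oai}. It also gives, for instance,
\[
\ucr{K_{n,n,n}}=3X(n)\big(X(2n)-X(n)\big),\qquad \ucr{K_{3,3,n}}=6X(n)+2\lfloor3n/2\rfloor+1 .
\]
For $t=3$ there are rectilinear drawings with $Z(n_1,n_2,n_3)$ crossings~\cite{Get}, so the rectilinear crossing number of every complete tripartite graph is determined as well.

The proof also restricts the shape of optimal drawings, already in the bipartite case. Two edges at a vertex of even degree $d$ are \emph{opposite} if they are $d/2$ steps apart in the cyclic order around the vertex. A cycle is \emph{straight} if its two edges at each of its vertices are opposite.

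\begin{theorem}\label{thm:straight}
Let $G$ be a complete multipartite graph with an even number of vertices and minimum degree at least $3$. In every crossing-minimal drawing of $G$, the edges between any two parts of even size decompose into straight $4$-cycles.
\end{theorem}

We build on the method of~\cite{OAIc}, which goes back in part to Tutte~\cite{Tut}. From it we take the encoding of cycles by polynomials with Lagrange weights, the plan of showing that a polynomial is determined by its values at the crossings, the local analysis at a vertex, and the use of orthogonality to gain a factor of two. From~\cite{SS} we take the use of generic parameters in characteristic two and of linear independence over the subfield of squares. The latter idea is also behind the anisotropy method of Papadakis and Petrotou~\cite{PP}.

The proofs for $K_n$ repeatedly divide by a polynomial that vanishes exactly on the pairs of edges sharing a vertex. We know of no substitute for this polynomial when there are three large parts. We divide instead by a determinant that is unrelated to adjacency. Showing that this division is possible is the main new step. It is done by a second descent, modelled on the local detector theorem of~\cite{SS}.

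Section~\ref{sec:setup} sets up the method, and Section~\ref{sec:vanish} contains the two descents. Section~\ref{sec:count} turns them into a lower bound, and Section~\ref{sec:even} estimates a term that appears only when $n$ is even. Theorems~\ref{thm:main} and~\ref{thm:straight} are proved in Section~\ref{sec:final}.

\subsection{Notes on AI}
This paper was written by an AI system. Its account of~\cite{OAIc} is based on the expositions~\cite{Bal,SS}. The proof of the lower bound uses neither Theorem~\ref{thm:oai} nor computer calculations.

\subsection{Notation}
Throughout, $G=K_{n_1,\dots,n_t}$ has parts $V_1,\dots,V_t$ and edge set $E$, and $d_i=n-n_i$ is the degree of the vertices in $V_i$. A quantity indexed by parts is also indexed by vertices, so $d_v=d_i$ for $v\in V_i$. We write $a_+=\max\{a,0\}$.

If some $d_i\le2$, then $G$ is $K_{1,a}$, $K_{2,a}$ or $K_{1,1,a}$. These graphs are planar and have $Z=0$, so we assume that all $d_i\ge3$.

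We fix a crossing-minimal drawing $G^D$ of $G$. As is well known, no edge of $G^D$ crosses itself or an adjacent edge, and two edges cross at most once. Let $\cX$ be the set of ordered pairs of crossing edges, so that $|\cX|=2\,\ucr G$. At each vertex $v$, let $<_v$ order the incident edges counterclockwise, starting anywhere.

\section{Polynomials on Line Arrangements}\label{sec:setup}

\subsection{Intersections of Cycles}
Over a field of characteristic two, a \emph{flow} is a function on $E$ that sums to zero over the edges at each vertex. Following~\cite{SS}, define $J\colon E\times E\to\F_2$ by letting $J(e,f)=1$ exactly when $(e,f)\in\cX$, or $e<_vf$ for some $v$, or $e=f$.

\begin{lemma}\label{lem:J}
There are $\sigma(v,f),\sigma'(v,f)\in\F_2$ such that for all $e,f\in E$,
\begin{equation}\label{eq:J}
J(e,f)=\sum_{v\in e}\sigma(v,f)+\sum_{v\in f}\sigma'(v,e).
\end{equation}
In particular, $\sum_{e,f}J(e,f)z(e)z'(f)=0$ for any two flows $z,z'$.
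\end{lemma}

\begin{proof}
Let $z'$ be a flow over $\F_2$. Color the faces of the drawing by $\F_2$ so that the color changes by $z'(f)$ across $f$. Let $\chi(v)$ be the color between the last and the first edge at $v$. For $e=vw$, the color just after $e$ at $v$ is $\chi(v)+\sum_{f>_ve}z'(f)$, and similarly at $w$. These two corners lie on different sides of $e$, so their colors differ by $z'(e)+\sum_{f:(e,f)\in\cX}z'(f)$. Hence $\sum_fJ(e,f)z'(f)=\chi(v)+\chi(w)$.

It follows that $J$ vanishes on $C\times C$, where $C$ is the space of flows over $\F_2$. So $J\in C^\perp\otimes\F_2^E+\F_2^E\otimes C^\perp$. Since $C^\perp$ is spanned by the vertex stars, this is~\eqref{eq:J}.
\end{proof}

\subsection{General Multipartite Setup}
Let $\K=\overline{\F}_2(\beta_v:v\in V(G))$, where the $\beta_v$ are independent variables. The monomials $\beta^S=\prod_{v\in S}\beta_v$, for $S\subseteq V(G)$, are linearly independent over the subfield $\K^{(2)}$ of squares. This subfield contains $\overline{\F}_2$.

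Choose distinct $\alpha_1,\dots,\alpha_t\in\overline{\F}_2$. For a point $p=(x,y)$ put
\[
u_i(p)=y+\alpha_ix,\qquad \ell_v=u_v+\beta_v,
\]
and let $L_v$ be the line $\ell_v=0$. Lines from the same part are parallel, and no three lines are concurrent. Thus the intersection points $p_e=(x_e,y_e)$ correspond to the edges $e=vw$ of $G$. With $\alpha_e=\alpha_v+\alpha_w$ we have
\begin{equation}\label{eq:pe}
\alpha_ep_e=\beta_w(1,\alpha_v)+\beta_v(1,\alpha_w).
\end{equation}
In particular, $u_i(p_e)\ne0$ for all $i$ and $e$. Put
\[
\Pi=\prod_v\ell_v,\qquad \Pi_v=\frac{\Pi}{\ell_v},\qquad \Pi_e=\frac{\Pi}{\ell_v\ell_w},\qquad \mu_e=\frac1{\alpha_e\Pi_e(p_e)}.
\]

We use $x$ as the coordinate on $L_v$. On this line $\Pi_v$ has degree $d_v$, its roots are the $x_e$ with $e\ni v$, and its derivative at $x_e$ is $1/\mu_e$. For a polynomial $q$ with $\deg q<d_v$, Lagrange interpolation gives
\begin{equation}\label{eq:partial}
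\sum_{e\ni v}\frac{\mu_eq(x_e)}{x+x_e}=\frac{q(x)}{\Pi_v(x)}.
\end{equation}
Hence $\sum_{e\ni v}\mu_eq(x_e)$ is the coefficient of $x^{d_v-1}$ in $q$, divided by the leading coefficient of $\Pi_v$. In particular,
\begin{equation}\label{eq:res}
\sum_{e\ni v}\mu_eq(x_e)=0\qquad\text{if }\deg q\le d_v-2.
\end{equation}

For a polynomial $g(p)$, let $\deg_ig$ be its degree in $x$ when it is written in the coordinates $(x,u_i)$. If $\deg_ig<d_i$ for all $i$, then
\begin{equation}\label{eq:interp}
g=\sum_e\frac{g(p_e)}{\Pi_e(p_e)}\,\Pi_e .
\end{equation}
Indeed, the difference of the two sides obeys the same degree bounds and vanishes at every $p_e$. So it vanishes on every $L_v$ and is divisible by $\Pi$. Since $\deg_i\Pi=d_i$, it is zero.

\subsection{Spaces of Polynomials}
For a vector $\mathbf a$ of nonnegative integers, let
\[
U(\mathbf a)=\{g\in\K[x,y]:\deg_ig\le a_i\text{ for all }i\}.
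\]
Spaces of this kind are familiar from the theory of power ideals~\cite{AP}. The space $U(\mathbf a)$ is graded. Its part of degree $j$ consists of the forms divisible by $\prod_iu_i^{(j-a_i)_+}$, and so has dimension $\phi(j)_+$, where
\[
\phi(j)=j+1-\sum_i(j-a_i)_+ .
\]
The function $\phi$ is concave and $\phi(0)=1$. Hence the degrees that occur form an interval, which we denote by $0\le j\le\tp(\mathbf a)$.

We need three such spaces. Put
\begin{align*}
r&=\lfloor n/2\rfloor-2, & s_i&=\lfloor(n_i-1)/2\rfloor, & k_i&=r-s_i,\\
r'&=\lfloor(n-1)/2\rfloor, & s'_i&=\lfloor n_i/2\rfloor, & k'_i&=r'-s'_i,
\end{align*}
and $\kappa_i=\lfloor(d_i-1)/2\rfloor$. Then $k'_i=\kappa_i+1=d_i/2$ if $n$ and $n_i$ are both odd, and $k'_i=\kappa_i$ otherwise. Moreover,
\begin{equation}\label{eq:k}
0\le k_i\le\kappa_i\le k'_i,\qquad k_i+k'_i=d_i-2,\qquad \kappa_i+k'_i\le d_i-1 .
\end{equation}
The difference $\Delta_i=k'_i-k_i$ is $\varepsilon_i$ for even $n$ and $\varepsilon_i+1$ for odd $n$. Let $U=U(\mathbf k)$ and $U'=U(\mathbf k')$.

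\begin{lemma}\label{lem:dim}
We have $\tp(\mathbf k)\le r$, $\tp(\mathbf k')\le r'$ and $\tp(\boldsymbol\kappa)\ge r'-1$. The dimensions of $U$ and $U'$ are
\[
h=\binom{r+2}2-\sum_i\binom{s_i+1}2,\qquad h'=\binom{r'+2}2-\sum_i\binom{s'_i+1}2 .
\]
\end{lemma}

\begin{proof}
We have $\sum s_i=(n-2t+c)/2$ and $\sum s'_i=(n-c)/2$. The number $2t-c$ is at least $2$ and has the parity of $n$. This gives $\phi(r)\ge0\ge\phi(r+1)$ for $\mathbf a=\mathbf k$, and $\phi(r')\ge0\ge\phi(r'+1)$ for $\mathbf a=\mathbf k'$. The first two bounds follow, and summing $\phi(j)$ gives the dimensions.

It remains to check that $\sum_i(r'-1-\kappa_i)_+\le r'-1$. For odd $n$ this sum is $\sum s_i\le(n-3)/2$. For even $n$ its terms are $(s'_i-1)_+\le(n_i-\min\{n_i,2\})/2$, and $\sum\min\{n_i,2\}\ge4$ because all $d_i\ge3$.
\end{proof}

We view $W=U\otimes U$ and $W'=U'\otimes U'$ as spaces of polynomials $P(p,p')$ in two points. Note that $W\subseteq W'$. We abbreviate $P(p_e,p_f)$ to $P(e,f)$, and we write $P^T(p,p')=P(p',p)$.

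For $g\in U$ and $g'\in U'$, the function $e\mapsto\mu_eg(p_e)g'(p_e)$ is a flow by~\eqref{eq:res} and~\eqref{eq:k}. Lemma~\ref{lem:J} therefore gives
\begin{equation}\label{eq:orth}
\sum_{e,f}J(e,f)\mu_e\mu_fP(e,f)Q(e,f)=0\qquad(P\in W,\ Q\in W').
\end{equation}

\section{Polynomials Vanishing at Crossings}\label{sec:vanish}

Let $W'_0$ consist of the polynomials in $W'$ that vanish on $L_v\times L_v$ for every $v$. Let $\cN$ consist of those $P\in W'_0$ with $P(e,f)=0$ for all $(e,f)\in\cX$. The goal of this section is to show that $\cN$ is small.

\begin{lemma}\label{lem:N}
We have $W\cap\cN=0$. If $n$ is even, then $\cN=0$. If $n$ is odd, then $\dim\cN\le\frac12\sum_i\varepsilon_i(n_i-1)^2$.
\end{lemma}

We will divide elements of $\cN$ by
\[
\omega(p,p')=xy'+x'y .
\]
Note that $\omega(e,f)\ne0$ for $e\ne f$. Indeed, if $e=vw$ and $v\notin f$, then~\eqref{eq:pe} gives $\alpha_e\omega(e,f)=\beta_vu_w(p_f)+\beta_wu_v(p_f)$, and $p_f$ does not involve $\beta_v$.

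\subsection{Restriction}
For a polynomial $P(p,p')$ put
\[
\overline P(p,\lambda)=P(p,\lambda p)\in\K[x,y,\lambda],\qquad \delta=1+\lambda .
\]
The points $(p,\lambda p)$ are dense in the irreducible quadric $\omega=0$, so $\overline P=0$ exactly when $\omega$ divides $P$. Transposition corresponds to the substitution $R^T(p,\lambda)=R(\lambda p,1/\lambda)$, under which $\delta^T=\delta/\lambda$. We extend $\deg_i$ to $\K[x,y,\lambda]$ by treating $\lambda$ as a constant. Define
\[
\cT=\{\overline Q:Q\in U(\boldsymbol\kappa)\otimes U(\boldsymbol\kappa)\},\qquad
\cA=\{\overline P:P\in W',\ \deg_i\overline P\le2\kappa_i\text{ for all }i\}.
\]
Both spaces are closed under transposition, and $\cT\subseteq\cA$. For $g\in\K[x,y]$ with homogeneous parts $g_j$, let $g^\flat=\sum_j\lambda^{\lfloor j/2\rfloor}g_j$.

\begin{lemma}\label{lem:div}
\begin{itemize}
\item[(a)] If $R$ lies in $\cT$ or in $\cA$ and $\delta\mid R$, then $R/\delta$ and $\lambda R/\delta$ lie in the same space.
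\item[(b)] If $R\in\cA$ and $\delta^2\mid R$, then $\lambda R/\delta^2\in\cT$.
\item[(c)] If $R\in\cT$, then $R(\cdot,1)^\flat\in\cT$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $R=\sum\lambda^bR_{j,b}$, where $R_{j,b}$ is a form of degree $j$. Call $\tau=\max\{b,j-b\}$ the \emph{height} of this term. Let $\mathbf a=\boldsymbol\kappa$ in the case of $\cT$, and $\mathbf a=\mathbf k'$ in the case of $\cA$.

If the parts of $U(\mathbf a)$ of degrees $j-b$ and $b$ are nonzero, then their products span all forms of degree $j$ in which each $u_i$ has multiplicity at least
\[
(j-b-a_i)_++(b-a_i)_+=\max\{0,\ \tau-a_i,\ j-2a_i\}.
\]
So $R$ belongs to the space in question if and only if every nonzero $R_{j,b}$ satisfies, for all $i$,
\begin{equation}\label{eq:member}
\tau\le\min\{j,\tp(\mathbf a)\},\qquad \deg_iR_{j,b}\le2\kappa_i,\qquad u_i^{(\tau-a_i)_+}\mid R_{j,b}.
\end{equation}
For fixed $j$, these conditions become weaker as $\tau$ decreases. This proves (c).

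In (a), the $(j,b)$ term of $R/\delta$ is $\sum_{b'\le b}R_{j,b'}=\sum_{b'>b}R_{j,b'}$. One of these two sums contains only terms of height at least $\tau$. So $R/\delta$ satisfies~\eqref{eq:member}, and so does $\lambda R/\delta=R+R/\delta$.

In (b), the $(j,b)$ term of $\lambda R/\delta^2$ is $\sum_{b'<b}(b-b')R_{j,b'}=\sum_{b'>b}(b'-b)R_{j,b'}$. One of these two sums contains only terms of height at least $\tau+1$. The claim follows from $k'_i\le\kappa_i+1$ and $\tp(\mathbf k')\le\tp(\boldsymbol\kappa)+1$.
\end{proof}

\subsection{A Functional Defined by the Drawing}

\begin{lemma}\label{lem:psi}
There is a linear map $\psi\colon\K[x,y,\lambda]\to\K$ with the following properties.
\begin{itemize}
\item[(a)] If $P\in\cN$ and $Q\in\cT$, then $\psi(\overline PQ)=0$.
\item[(b)] If $H$ is the product of an element of $\cA$ and an element of $\cT$, and $\delta\mid H$, then
\[
\psi(H+H^T)=\sum_{e=vw}\frac{\alpha_e\mu_e^2}{\beta_v\beta_w}\,(H/\delta)(p_e,1).
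\]
\item[(c)] If $\psi(\delta R^2)=0$ for some $R\in\K[x,y,\lambda]$, then $\psi(\delta R\,\Pi_e^\flat)=0$ for every edge $e$.
\end{itemize}
\end{lemma}

\begin{proof}
For an edge $f$ and a vertex $v\notin f$, let $\lambda_{vf}=\beta_v/u_v(p_f)$. Then $p_{vf}=\lambda_{vf}p_f$ is the zero of $\omega(\cdot,p_f)$ on $L_v$. It is none of the points $p_e$ on this line, so $\Pi_v(p_{vf})\ne0$. Put
\[
\rho_{vf}=\frac{\mu_f}{u_v(p_f)\Pi_v(p_{vf})},\qquad q_{vf}=(p_{vf},1/\lambda_{vf}),\qquad q'_{vf}=(p_f,\lambda_{vf}),
\]
and define
\[
\psi(R)=\sum_f\sum_{v\notin f}\rho_{vf}\big(\sigma(v,f)R(q_{vf})+\sigma'(v,f)R(q'_{vf})\big).
\]

Suppose that $R(p,p')$ has $\deg_i<d_i$ in each of the two points, for all $i$. Suppose also that $R(\cdot,p_f)$ and $R(p_f,\cdot)$ vanish to second order at $p_f$, for all $f$. We claim that
\begin{equation}\label{eq:psi}
\psi(\overline R)=\sum_{e\ne f}J(e,f)\mu_e\mu_f\frac{R(e,f)}{\omega(e,f)}.
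\end{equation}
Substitute~\eqref{eq:J} on the right. The coefficient of $\sigma(v,f)$ becomes
\[
\mu_f\sum_{e\ni v,\,e\ne f}\mu_e\frac{R(e,f)}{\omega(e,f)}.
\]
On $L_v$, the function $\omega(\cdot,p_f)$ is linear in $x$ with leading coefficient $u_v(p_f)$. If $v\notin f$, then~\eqref{eq:partial} shows that the coefficient equals $\rho_{vf}R(p_{vf},p_f)=\rho_{vf}\overline R(q_{vf})$. If $v\in f$, then $R(\cdot,p_f)/\omega(\cdot,p_f)$ is a polynomial on $L_v$ of degree at most $d_v-2$ that vanishes at $p_f$, so the coefficient is zero by~\eqref{eq:res}. The coefficients of $\sigma'$ are found in the same way. This proves~\eqref{eq:psi}.

\smallskip
(a) Lift $Q$ to $Q_0\in U(\boldsymbol\kappa)\otimes U(\boldsymbol\kappa)$. The polynomials $P(\cdot,p_f)$ and $P(p_f,\cdot)$ vanish on both lines through $p_f$. Together with~\eqref{eq:k}, this shows that~\eqref{eq:psi} applies to $PQ_0$. Every term on the right is zero.

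\smallskip
(b) By~\eqref{eq:k} we have $H=\overline{H_0}$, where $H_0$ has $\deg_i<d_i$ in each point. Also $H_0(p,p)=0$. Differentiating this identity shows that $H_0+H_0^T$ has zero gradient along the diagonal, so~\eqref{eq:psi} applies to it. For $e\ne f$, the sum $J(e,f)+J(f,e)$ is $1$ exactly when $e$ and $f$ are adjacent. Hence
\[
\psi(H+H^T)=\sum_e\sum_{v\in e}\mu_e\sum_{f\ni v,\,f\ne e}\mu_f\frac{H_0(e,f)}{\omega(e,f)}.
\]
On $L_v$ we have $\omega(p_e,\cdot)=\beta_v(x+x_e)$, so $H_0(p_e,\cdot)/\omega(p_e,\cdot)$ is a polynomial of degree at most $d_v-2$. Let $\xi$ be the differential of $H_0(p_e,\cdot)$ at $p_e$. By~\eqref{eq:res}, the innermost sum is $\mu_e\xi(1,\alpha_v)/\beta_v$. By~\eqref{eq:pe}, the two ends of $e=vw$ together contribute $\alpha_e\mu_e^2\xi(p_e)/(\beta_v\beta_w)$. Finally, $\xi(p_e)=\partial_\lambda H(p_e,1)=(H/\delta)(p_e,1)$.

\smallskip
(c) Let $F(p,\lambda)=\Pi(p)\Pi(\lambda p)$ and $\partial=\partial_x\partial_y\partial_\lambda$. Let $q$ be $q_{vf}$ or $q'_{vf}$, where $f=ww'$. Exactly three factors of $F$ vanish at $q$. Their Jacobian matrices in the two cases are
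\[
\begin{pmatrix}\alpha_v&1&0\\ \lambda\alpha_w&\lambda&u_w(p)\\ \lambda\alpha_{w'}&\lambda&u_{w'}(p)\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}\alpha_w&1&0\\ \alpha_{w'}&1&0\\ \lambda\alpha_v&\lambda&u_v(p)\end{pmatrix},
\]
and each has determinant $\alpha_fu_v(p_f)$ at $q$. By the product rule, $\partial F(q)$ is the permanent of this matrix times the remaining factors of $F$. Permanents and determinants agree in characteristic two. Thus $\partial F(q)=1/\rho_{vf}$, and likewise $\partial(\delta F)(q)=\delta(q)/\rho_{vf}$.

Next, expand
\[
F=\prod_v(\lambda u_v^2+\beta_v^2+\beta_v\delta u_v)=\sum_S\beta^SF_S,\qquad
F_S=\delta^{|S|}\prod_{v\in S}u_v\prod_{v\notin S}(\lambda u_v^2+\beta_v^2).
\]
The polynomial $\partial(\delta F_S)$ has coefficients in $\K^{(2)}$ and only even exponents. So it equals $G_S^2$ for some $G_S\in\K[x,y,\lambda]$. At the point $q$ we obtain
\[
\rho_{vf}\,\delta R^2=\rho_{vf}^2R^2\,\partial(\delta F)=\sum_S\beta^S(\rho_{vf}RG_S)^2 .
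\]
Since $\sigma$ and $\sigma'$ take values in $\F_2$, summing gives $\psi(\delta R^2)=\sum_S\beta^S\psi(RG_S)^2$. If the left side is zero, then $\psi(RG_S)=0$ for every $S$.

Take $S$ to be the two ends of $e$, and let $\Pi_{e,j}$ be the homogeneous parts of $\Pi_e$. Then
\[
G_S^2=\alpha_e\delta^2\,\partial_\lambda\Big(\delta\sum_j\lambda^j\Pi_{e,j}^2\Big)
=\alpha_e\delta^2\sum_j\lambda^{2\lfloor j/2\rfloor}\Pi_{e,j}^2 .
\]
So $G_S$ is a nonzero scalar multiple of $\delta\,\Pi_e^\flat$.
\end{proof}

\subsection{Descent}
Let $\cZ$ be the space of all $R\in\cA$ such that $\delta^2\mid R$ and $\psi(RQ)=0$ for every $Q\in\cT$.

\begin{lemma}\label{lem:Z}
$\cZ=0$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:descent}
\text{if $R\in\cZ$ and $\delta^3\mid R$, then $\lambda R/\delta\in\cZ$ and $R/\delta\in\cZ$.}
\end{equation}
By Lemma~\ref{lem:div}, both $M=\lambda R/\delta^2$ and $\lambda M/\delta$ lie in $\cT$. Hence $\psi(\delta M^2)=\psi(R\cdot\lambda M/\delta)=0$.

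Let $Q\in\cT$ and $g=Q(\cdot,1)$. Since $\deg_ig\le2\kappa_i<d_i$, the polynomial $g$ is a combination of the $\Pi_e$ by~\eqref{eq:interp}. Lemma~\ref{lem:psi}(c) now gives $\psi(\delta Mg^\flat)=0$. The polynomial $Q+g^\flat$ lies in $\cT$ and is divisible by $\delta$, so
\[
\psi(\delta MQ)=\psi\big(\delta M(Q+g^\flat)\big)=\psi\big(R\cdot\lambda(Q+g^\flat)/\delta\big)=0 .
\]
Thus $\delta M=\lambda R/\delta$ lies in $\cZ$, and so does $R/\delta=R+\lambda R/\delta$. This proves~\eqref{eq:descent}.

Next, $\cZ$ is closed under transposition. Indeed, for $R\in\cZ$ and $Q\in\cT$, Lemma~\ref{lem:psi}(b) with $H=RQ^T$ gives $\psi(R^TQ)=\psi(RQ^T)=0$.

Suppose that $\cZ\ne0$. Then $\cZ$ contains some $R\ne0$ with $R=R^T$, because a nonsymmetric element can be added to its transpose. Choose such an $R$ for which the multiplicity $j$ of $\delta$ in $R$ is least. The polynomial $M=\lambda R/\delta^2\in\cT$ is also symmetric. If $j\ge4$, then $M\in\cZ$ by two applications of~\eqref{eq:descent}, contrary to the choice of $R$. There remain two cases.
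\begin{itemize}
\item If $j=2$, let $H=(R/\delta)M$. Then $H+H^T=RM$.
\item If $j=3$, let $H=(M/\delta)M$. Then $H+H^T=M^2=(\lambda R/\delta)(M/\delta)$.
\end{itemize}
In both cases $H+H^T$ is the product of an element of $\cZ$ and an element of $\cT$, so $\psi(H+H^T)=0$. In both cases $(H/\delta)(\cdot,1)=g^2$, where $g=(R/\delta^j)(\cdot,1)\ne0$. Lemma~\ref{lem:psi}(b) yields
\[
\sum_{e=vw}\beta_v\beta_w\cdot\alpha_e\Big(\frac{\mu_eg(p_e)}{\beta_v\beta_w}\Big)^2=0 .
\]
The products $\beta_v\beta_w$ are independent over $\K^{(2)}$, so $g(p_e)=0$ for all $e$. Since $\deg_ig\le2\kappa_i<d_i$, equation~\eqref{eq:interp} gives $g=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:N}]
Let $P\in\cN$. The polynomial $P(p,p)$ has degree at most $2r'<n$ and vanishes on $n$ lines, so $\delta\mid\overline P$. Since $P(p_e,\cdot)$ vanishes to second order at $p_e$, the polynomial $(\overline P/\delta)(\cdot,1)$ vanishes at every $p_e$. By~\eqref{eq:interp},
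\begin{equation}\label{eq:two}
\delta^2\mid\overline P\qquad\text{provided that $\deg_i\overline P<d_i$ for all $i$.}
\end{equation}

Let $\cN_0=\{P\in\cN:\overline P\in\cA\}$. This space contains $W\cap\cN$, because $k_i\le\kappa_i$. If $P\in\cN_0$, then $\overline P\in\cZ$ by~\eqref{eq:two} and Lemma~\ref{lem:psi}(a). So $\overline P=0$ by Lemma~\ref{lem:Z}, and $\omega\mid P$.

The quotient $P/\omega$ has $\deg_i\le k'_i-1\le\kappa_i$ in each point. It vanishes on $\cX$, where $\omega$ is nonzero. It also vanishes on each $L_v\times L_v$, where $\omega=\beta_v(x+x')$. Thus $P/\omega\in\cN_0$. The division can be repeated indefinitely, so $\cN_0=0$.

If $n$ is even, then $\mathbf k'=\boldsymbol\kappa$, so $\cN=\cN_0$ and we are done.

Let $n$ be odd. Then $P\in\cN$ lies in $\cN_0$ as soon as, for each odd $n_i$, the coefficients of $x^{d_i}$ and $x^{d_i-1}$ in $\overline P$ vanish in the coordinates $(x,u_i,\lambda)$. Fix such an $i$ and write $k=k'_i=d_i/2$, $s=s'_i$ and $u=u_i$. Expand $P=\sum_{a,b\le k}x^ax'^bP_{a,b}(u,u')$, where $P_{a,b}$ has bidegree at most $(r'-a,r'-b)$. The two coefficients are $\lambda^kC_i(u,\lambda u)$ and $\lambda^{k-1}u^{-1}C'_i(u,\lambda u)$, where
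\[
C_i=P_{k,k},\qquad C'_i=uP_{k,k-1}+u'P_{k-1,k}.
\]
These have bidegrees at most $(s,s)$ and $(s+1,s+1)$.

Since $\delta\mid\overline P$, the polynomial $C_i$ is divisible by $u+u'$. So $C_i=0$ amounts to at most $s^2$ linear conditions on $P$. Once these conditions hold for all odd parts,~\eqref{eq:two} shows that $C'_i$ is divisible by $(u+u')^2$. So $C'_i=0$ amounts to at most $s^2$ further conditions. As $2s^2=(n_i-1)^2/2$, the bound follows.
\end{proof}

\section{Counting Crossings}\label{sec:count}

We now convert Lemma~\ref{lem:N} into a lower bound. Let $\cK$ be the space of all $P\in W$ that vanish on $\cX$. A \emph{dart} is a pair $(v,e)$ with $v\in e$, thought of as the edge $e$ directed away from $v$. A \emph{labeling} of $P\in\cK$ is a function $\theta$ from darts to $\K$ such that
\begin{equation}\label{eq:label}
\theta(v,e)+\theta(w,e)=\mu_eP(e,e)\qquad\text{for every edge }e=vw.
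\end{equation}
Let $\mathcal Q_v$ be the space of polynomials $q(x,x')$ of degree at most $k'_v$ in each variable. A labeled polynomial $(P,\theta)$ defines a linear functional on each $\mathcal Q_v$ by
\[
B_v(q)=\sum_{e<_vf}\mu_e\mu_fP(e,f)q(x_e,x_f)+\sum_{e\ni v}\theta(v,e)\mu_eq(x_e,x_e).
\]
Let $\cL$ be the space of labeled polynomials for which every $B_v$ is zero.

\begin{lemma}\label{lem:count}
$\displaystyle 2\,\ucr G\ge h^2+h'^2-\sum_in_i(k'_i+1)^2+|E|-\dim\cN-\dim\cL$.
\end{lemma}

\begin{proof}
By~\eqref{eq:orth}, the images of $W$ and $W'_0$ in $\K^{\cX}$ are orthogonal for the nondegenerate diagonal form with entries $\mu_e\mu_f$. Hence
\[
|\cX|\ge(h^2-\dim\cK)+(\dim W'_0-\dim\cN).
\]
Restriction to the sets $L_v\times L_v$ maps $W'$ onto a subspace of $\bigoplus_v\mathcal Q_v$ of dimension $h'^2-\dim W'_0$. By~\eqref{eq:orth} and~\eqref{eq:label}, the functional $\bigoplus_vB_v$ of any labeled polynomial annihilates this subspace. The labeled polynomials form a space of dimension $\dim\cK+|E|$. Therefore
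\[
\dim\cK+|E|-\dim\cL\le\sum_v(k'_v+1)^2-h'^2+\dim W'_0 .
\]
Adding the two inequalities proves the lemma.
\end{proof}

The condition $B_v=0$ is very restrictive.

\begin{lemma}\label{lem:local}
Let $(P,\theta)\in\cL$, and let $v$ be a vertex.
\begin{itemize}
\item[(a)] If $\theta(v,e)=0$ for all $e\ni v$, then $P$ vanishes on $L_v\times L_v$.
\item[(b)] If $k_v<k'_v$, then $\theta$ vanishes on both darts of every edge at $v$.
\item[(c)] If $k_v=k'_v$, and $e^*$ is opposite to $e=vw$ at $v$, then $\theta(v,e^*)=\theta(w,e)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $d,k,k'$ for $d_v,k_v,k'_v$. Let $e_1,\dots,e_d$ be the edges at $v$ in order, with indices modulo $d$. By~\eqref{eq:res}, the matrix with entries $\mu_e\mu_fP(e,f)q(x_e,x_f)$, for $e,f\ni v$, has zero row and column sums. So moving the first edge to the last position does not change $B_v$, and we may start the order anywhere.

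For a set $I$ of $k+2$ indices, let $g_I(x)=\prod_{a\notin I}(x+x_{e_a})$, which has degree $k'$. We evaluate $B_v$ at $q=g_I(x)g_{I'}(x')$.

Fix $a$ and $0\le j\le k+1$, and assume that $j\ge1$ or $k<k'$. Take
\[
I=\{a,\dots,a+k+1\},\qquad I'=\{a+j-k-1,\dots,a+j\}.
\]
The range from $a+j-k-1$ to $a+k+1$ has $2k+3-j\le d$ elements, and we start the order at its beginning. Then $B_v(q)=0$ is a linear relation, with all coefficients nonzero, among
\[
P(e_b,e_{b'})\quad(a\le b<b'\le a+j)\qquad\text{and}\qquad\theta(v,e_b)\quad(a\le b\le a+j).
\]

In (a), induction on $j$ gives $P(e_a,e_{a+j})=0$ for all $a$ and $1\le j\le k+1$. Since $P$ has bidegree at most $(k,k)$ on $L_v\times L_v$, it vanishes there.

In (b), the case $j=0$ gives $\theta(v,e_a)=0$ for all $a$. The other darts are covered by (a) and~\eqref{eq:label}.

In (c) we have $d=2k+2$. Start the order so that $e=e_d$ and $e^*=e_{k+1}$. Take $I=\{k+1,\dots,d\}$ and $I'=\{d,1,\dots,k+1\}$. By~\eqref{eq:res}, the numbers $\mu_eq(x_e,x_e)$ and $\mu_{e^*}q(x_{e^*},x_{e^*})$ have a common value $q_0\ne0$. Only pairs with second edge $e$ contribute to the first sum in $B_v(q)$, and by~\eqref{eq:res} that sum is $\mu_eP(e,e)q_0$. Hence $\mu_eP(e,e)=\theta(v,e)+\theta(v,e^*)$. Now compare with~\eqref{eq:label}.
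\end{proof}

If $(P,0)\in\cL$, then $P\in W\cap\cN=0$ by Lemmas~\ref{lem:local}(a) and~\ref{lem:N}. So an element of $\cL$ is determined by its labeling. When $n$ is odd, Lemma~\ref{lem:local}(b) applies at every vertex, and therefore
\begin{equation}\label{eq:Lodd}
\cL=0\qquad\text{for odd }n.
\end{equation}

\section{Graphs of Even Order}\label{sec:even}

In this section $n$ is even. Then $k_v=k'_v$ holds exactly when $v$ has even degree, that is, when $v$ lies in a part of even size. Let $E_0$ be the set of edges with both ends in such parts.

\begin{lemma}\label{lem:even}
We have $\dim\cL\le|E_0|/2$. If equality holds, then $E_0$ decomposes into straight $4$-cycles, each of which meets only two parts.
\end{lemma}

By Lemma~\ref{lem:local}(c), labelings are constant along walks that go straight ahead. This would suffice if no such walk were a triangle. To deal with triangles we need one more relation. For $e=vw$ put
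\[
\varphi_e=(\alpha_v+\alpha_w)(\beta_v+\beta_w)=(\alpha_v^2+\alpha_w^2)x_e .
\]

\begin{lemma}\label{lem:iso}
If $(P,\theta),(P',\theta')\in\cL$, then $\sum_{(v,e)}\varphi_e\,\theta(v,e)\theta'(v,e)=0$, where the sum is over all darts.
\end{lemma}

\begin{proof}
We begin with two facts about $U$. The first is that
\begin{equation}\label{eq:phi}
\sum_e\varphi_e\mu_eg(p_e)g'(p_e)=0\qquad(g,g'\in U).
\end{equation}
The left side equals $\sum_i\alpha_i^2\sum_{v\in V_i}\sum_{e\ni v}\mu_ex_e\,(gg')(p_e)$. The product $gg'$ has $\deg_i\le d_i-2$ and total degree at most $2r=n-4$. So its coefficient of $x^{d_i-2}$ is a polynomial $b(u_i)$ of degree at most $n_i-2$. By~\eqref{eq:partial}, the innermost sum is $b(\beta_v)/\prod_{w\in V_i\setminus\{v\}}(\beta_v+\beta_w)$, up to a factor that depends only on $i$. These quotients sum to zero over $v\in V_i$, by Lagrange interpolation. This proves~\eqref{eq:phi}.

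The second fact concerns a function $A\colon E\to\K$. Suppose that for every $v$, the values of $A$ on the edges $e\ni v$ are given by a polynomial in $x_e$ of degree at most $k_v$. We claim that $A(e)=g(p_e)$ for some $g\in U$.

Let $g=\sum_eA(e)\Pi_e/\Pi_e(p_e)$. We may assume that $g\ne0$. Let $j\le n-2$ be its degree. On $L_v$ it has degree less than $d_v$, and hence at most $k_v$. For $a>k_i$, the coefficient of $x^a$ in $g$ is thus a polynomial in $u_i$ of degree at most $j-a$ with $n_i$ roots. It follows that
\[
\deg_ig\le\max\{k_i,\ j-n_i\}.
\]
Counting the factors $u_i$ in the leading form of $g$ gives $\sum_i\min\{n_i,j-k_i\}-j\le0$. The left side is concave in $j$. It is positive at $j=r+1$, where the sum is $\sum\lceil n_i/2\rceil$, and at $j=n-2$, where the sum is $n$. So $j\le r$. Then $j-n_i\le k_i$, and $g\in U$ as claimed.

Now let $g\in U$. For each edge $e$, the function $\zeta_e(f)=\mu_fP(e,f)g(p_f)$ is a flow that vanishes on the edges crossing $e$. For a dart $(v,e)$ put
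\[
A_g(v,e)=\sum_f\sigma(v,f)\zeta_e(f)+\sum_{f>_ve}\zeta_e(f)+\theta(v,e)g(p_e).
\]
For $e=vw$, we compute $\sum_fJ(e,f)\zeta_e(f)$ once from~\eqref{eq:J} and once from the definition of $J$. This gives
\[
\sum_f\big(\sigma(v,f)+\sigma(w,f)\big)\zeta_e(f)=\sum_{f>_ve}\zeta_e(f)+\sum_{f>_we}\zeta_e(f)+\zeta_e(e).
\]
By~\eqref{eq:label}, we get $A_g(v,e)=A_g(w,e)$. So $A_g$ is a function on $E$.

Fix $v$. The first term of $A_g(v,e)$ is a polynomial in $x_e$ of degree at most $k_v$. Since $B_v=0$, the sum of the other two terms is orthogonal, with weights $\mu_e$, to all polynomials of degree at most $k'_v$. By~\eqref{eq:res} and a dimension count, it too is a polynomial of degree at most $k_v$. By the second fact, $A_g$ is given by an element of $U$.

Write $P'(p,p')=\sum_lg_l(p)g'_l(p')$. Apply~\eqref{eq:phi} to each pair $A_{g_l},g'_l$, and sum over $l$. To state the result, choose an end $v_e$ of each edge. Put $\theta_e=\theta(v_e,e)$ and $z_e=\mu_eP(e,e)$, and define $\theta'_e,z'_e$ similarly. Let $m(e,f)$ be $\sigma(v_e,f)+1$ if $f>_{v_e}e$, and $\sigma(v_e,f)$ otherwise. We obtain
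\begin{equation}\label{eq:star}
\sum_{e,f}\varphi_e\mu_e\mu_f\,m(e,f)P(e,f)P'(f,e)=\sum_e\varphi_e\theta_ez'_e .
\end{equation}

The polynomial $P'^T$ with the labeling $\theta'(v,e)+z'_e$ also belongs to $\cL$. Indeed, by~\eqref{eq:res}, replacing $e<_vf$ by $e>_vf$ in the first sum of $B_v$ changes that sum by exactly its diagonal terms. The left side of~\eqref{eq:star} is unchanged when $(P,P')$ is replaced by $(P'^T,P^T)$. Comparing the two right sides gives
\[
0=\sum_e\varphi_e\big(\theta_ez'_e+(\theta'_e+z'_e)z_e\big)=\sum_e\varphi_e\big(\theta_e\theta'_e+(\theta_e+z_e)(\theta'_e+z'_e)\big).
\]
By~\eqref{eq:label}, this is the required sum over darts.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:even}]
If $e=wv$ and $v$ has even degree, define the \emph{successor} of the dart $(w,e)$ to be $(v,e^*)$, where $e^*$ is opposite to $e$ at $v$. This partial map is injective. Call its cycles \emph{tours}. Tours use only edges of $E_0$, so their total length is at most $2|E_0|$. Each tour has length at least $3$.

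Let $(P,\theta)\in\cL$. By Lemma~\ref{lem:local}(c), a dart and its successor have the same label. A dart that is in no tour leads eventually to a vertex of odd degree, so its label is zero by Lemma~\ref{lem:local}(b). Hence $\cL$ embeds in the space of functions on tours.

Let the \emph{weight} of a tour be the sum of $\varphi_e$ over its darts. Suppose that $N_0$ tours have weight zero and $N_1$ tours have nonzero weight. By Lemma~\ref{lem:iso}, the projection of $\cL$ to the latter tours is totally isotropic for a nondegenerate bilinear form. Therefore
\[
\dim\cL\le N_0+N_1/2 .
\]
In the weight of a cycle, the coefficient of $\beta_v$ is $\alpha_w+\alpha_{w'}$, where $w$ and $w'$ are the neighbors of $v$ on the cycle. So every triangle has nonzero weight, and $4N_0+3N_1\le2|E_0|$. This gives $\dim\cL\le|E_0|/2$.

Equality forces $N_1=0$, and forces every dart of $E_0$ to lie in a tour of length $4$. Such a tour is a straight $4$-cycle. As its weight is zero, its nonconsecutive vertices lie in the same part.
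\end{proof}

\section{Harborth's Conjecture}\label{sec:final}

It remains to compare our bound with Harborth's formula. Put
\[
\eta=\begin{cases}\frac12|E_0|&\text{if $n$ is even,}\\[2pt] \frac12\sum_i\varepsilon_i(n_i-1)^2&\text{if $n$ is odd,}\end{cases}
\qquad\qquad
\Lambda=h^2+h'^2-\sum_in_i(k'_i+1)^2+|E| .
\]

\begin{lemma}\label{lem:formula}
$\Lambda-\eta=2Z(n_1,\dots,n_t)$.
\end{lemma}

\begin{proof}
Let $Y(a)=a(a-2)$, so that $4X(a)=Y(a)+(a\bmod2)$. Let $\gamma=\lfloor c/2\rfloor$ and
\[
Z_0=|E|^2-2\sum_in_id_i^2+4|E| .
\]
Expanding with $|E|=\sum_{i<j}n_in_j$ and $d_i=\sum_{j\ne i}n_j$ gives the identities
\begin{align*}
6\sum_{i<j<k<l}n_in_jn_kn_l+\sum_iY(n_i)Y(d_i)-\sum_{i<j}Y(n_i)Y(n_j)&=Z_0,\\
\sum_i\varepsilon_iY(d_i)-\sum_i(c-\varepsilon_i)Y(n_i)&=2\sum_{i<j}(c-\varepsilon_i-\varepsilon_j)n_in_j .
\end{align*}
Substituting them in the definition of $Z$, we get
\begin{equation}\label{eq:16Z}
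16Z=Z_0+\sum_{i<j}2\Big\lceil\frac{c-\varepsilon_i-\varepsilon_j}2\Big\rceil n_in_j+\sum_{d_i\text{ odd}}Y(n_i)+C .
\end{equation}
Here $C=6\binom\gamma2-\binom c2+|\{i:n_i\text{ and }d_i\text{ are odd}\}|$. This is $\gamma^2$ for even $n$ and $\gamma^2-4\gamma$ for odd $n$.

For the other side, let $\nu=\gamma$ for even $n$ and $\nu=\gamma+2$ for odd $n$. Lemma~\ref{lem:dim} and~\eqref{eq:k} give
\[
2(h+h')=|E|+\nu,\qquad 2(h'-h)=\sum_in_i\Delta_i,\qquad 2(k'_i+1)=d_i+\Delta_i .
\]
Hence
\begin{align*}
8\Lambda&=(|E|+\nu)^2+\Big(\sum_in_i\Delta_i\Big)^2-2\sum_in_i(d_i+\Delta_i)^2+8|E|\\
&=Z_0+\sum_{i<j}\big(2\nu-4+2(2-\Delta_i)(2-\Delta_j)\big)n_in_j+\sum_i\Delta_i^2Y(n_i)+\nu^2 .
\end{align*}

Let $n$ be even, so that $\Delta_i=\varepsilon_i$. The coefficient of $n_in_j$ is $c+4$, $c$ or $c-2$, according as $\varepsilon_i+\varepsilon_j$ is $0$, $1$ or $2$. Subtracting $8\eta=4|E_0|$ changes the first of these to $c$, and the result is~\eqref{eq:16Z}.

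Let $n$ be odd, so that $\Delta_i=\varepsilon_i+1$. The three coefficients are now $c+1$, $c-1$ and $c-1$, as in~\eqref{eq:16Z}. Subtracting $8\eta=4\sum_i\varepsilon_iY(n_i)+4c$ removes the terms $4Y(n_i)$ of the odd parts. It leaves the constant $(\gamma+2)^2-4c=\gamma^2-4\gamma$, and again the result is~\eqref{eq:16Z}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:N}, equation~\eqref{eq:Lodd} and Lemma~\ref{lem:even} show that $\dim\cN+\dim\cL\le\eta$ for both parities of $n$. By Lemmas~\ref{lem:count} and~\ref{lem:formula},
\begin{equation}\label{eq:final}
2\,\ucr G\ge\Lambda-\dim\cN-\dim\cL\ge\Lambda-\eta=2Z(n_1,\dots,n_t).
\end{equation}
The reverse inequality is Theorem~\ref{thm:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:straight}]
By Theorem~\ref{thm:main}, equality holds throughout~\eqref{eq:final} for every crossing-minimal drawing. For even $n$ this means that $\dim\cL=|E_0|/2$, and Lemma~\ref{lem:even} gives the decomposition.
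\end{proof}

\section{Conclusion}

Taking all parts of size one or two in Theorem~\ref{thm:main} determines the crossing number of $K_n$ with any matching removed. For $n=2a$ and a matching of $j$ edges it equals $H(n)-j\binom{a-1}2$, the value conjectured by Mohar~\cite{Moh}.

Lemma~\ref{lem:local} relies on the fact that adjacent edges do not cross. So we have not shown that Harborth's formula holds for the independent odd crossing number, as it does for $K_n$ and $K_{m,n}$~\cite{SS}. The analogous questions for $d$-dimensional complexes drawn in $\mathbb R^{2d}$, studied by Hubard, Ndiaye and Sol\'e-Pi~\cite{HNS}, also lie beyond the present argument.

\end{document}
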